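\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{con}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\rk}{\operatorname{rank}}

\title{\bf Density of rational points on abelian varieties with complex multiplication and descent to real subfields}
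\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
Momot related the arithmetic of real-analytic subgroups of a commutative algebraic group to quotients which are defined over a real field. We refine his criterion for descent to an exact dimension formula. We also sharpen the transcendence estimate which feeds it, by counting the periods over $\Qb$ rather than over $\Q$. For abelian varieties of CM type this proves Mazur's conjecture on the density of rational points, and Momot's complex version of it for finitely generated groups, in every dimension and for every positive rank. In dimension $g$ the earlier results required rank $g^2-g+1$ and $4g^2-2g+1$, respectively. Here are three of our statements.

\medskip\noindent
\textit{Let $A$ be a simple abelian variety over $\Q$ which is of CM type over $\Qb$. If $A(\Q)$ is infinite, then its closure contains the identity component of $A(\R)$.}

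\medskip\noindent
\textit{Let $A$ be a simple abelian variety of dimension $g$ over a real number field, whose periods span a $\Qb$-vector space of dimension $g+\varepsilon$. Then the closure of every group of rational points of rank $>\varepsilon(g-1)$ contains the identity component of $A(\R)$.}

\medskip\noindent
\textit{On an abelian variety of CM type, the real coordinates of a logarithm of an algebraic point with respect to a basis of periods are rational or transcendental.}

\medskip\noindent
We also disprove the conjecture which Momot proposed for arbitrary commutative groups. Mazur's conjecture for a general abelian variety is not proved here.

\section{Introduction}

\subsection{Analytic subgroups and the theorems of Waldschmidt and W\"ustholz}

We regard $\Qb$ as a subfield of $\C$ and put $K=\Qb\cap\R$. Let $G$ be a connected commutative algebraic group over $\Qb$ with Lie algebra $\fg$. We write $\Lambda=\Lambda_G\subset\fg(\C)$ for the kernel of the exponential map and $\cL_G=\exp_G^{-1}(G(\Qb))$ for the $\Q$-vector space of logarithms of algebraic points. If $F$ is a subfield of $\C$ and $X$ is a subset of a complex vector space, then $FX$ is the $F$-span of $X$ \emph{inside that space}.

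Let $\Ga^{a}\times\Gm^{m}$ be the largest linear quotient of $G$. Then $G$ is isogenous to a product $\Ga^a\times\Gm^m\times G_2$, and we set
$$\nu(G)=m+2\dim G_2 .$$
This number is invariant under isogenies and additive on products. We have $\nu(G)\geq\rk\Lambda$, with equality if $G_2$ is an abelian variety.

Two classical theorems supply the transcendence theory used below. The first is the algebraic subgroup theorem \cite[Theorem 4.1]{W88}, which combines the methods of Gel'fond and Schneider.

\begin{theorem}[Waldschmidt]\label{W}
Let $V$ be a proper complex subspace of $\fg(\C)$ and let $\kappa=\rk(\Lambda\cap V)$. Let $\fw$ be a $\Qb$-subspace of $\fg$ contained in $V$, and let $Y$ be a finite-dimensional $\Q$-subspace of $V\cap\cL_G$. Then there is a connected algebraic subgroup $G'\subset G$ over $\Qb$ such that $\fw+\fg'\neq\fg$ and
$$\big(\lambda+\nu(G/G')\big)\cdot\operatorname{codim}V\;\leq\;\big(\nu(G)-\kappa\big)\cdot\dim\fg/(\fw+\fg').$$
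Here $\lambda$ is the dimension over $\Q$ of the image of $Y$ in $\fg(\C)/(\fg'(\C)+\Q\Lambda)$.
\end{theorem}

In \cite{W88} the group is given as a product $\Ga^{d_0}\times\Gm^{d_1}\times G_2$, and the inequality reads $(\lambda+\delta_1+2\delta_2)(d-n)\leq(\delta-\tau)(d_1+2d_2-\kappa)$. The form above follows because it is invariant under isogenies and $\delta_1+2\delta_2\geq\nu(G/G')$.

The second is the analytic subgroup theorem \cite{Wu}; see also \cite[Ch.\,6]{HW}.

\begin{theorem}[W\"ustholz]\label{AST}
For $u\in\cL_G$, the smallest $\Qb$-subspace $\mathfrak{t}\subset\fg$ with $u\in\mathfrak{t}(\C)$ is the Lie algebra of a connected algebraic subgroup of $G$.
\end{theorem}

\subsection{From real fields of definition to density of rational points}

For an abelian variety $A$ over $K$ we denote by $A(\R)^0$ the identity component of $A(\R)$. Closures are taken in the analytic topology unless they are called Zariski closures.

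\begin{con}[Mazur \cite{Ma92,Ma95}]\label{conMazur}
If $A$ is a simple abelian variety over $\Q$ and $A(\Q)$ has positive rank, then the closure of $A(\Q)$ contains $A(\R)^0$.
\end{con}

\begin{con}[Momot {\cite[Conj.\,1.2.2]{Mo}}]\label{conMomot}
Let $A$ be a simple abelian variety of dimension $g$ over $\Qb$, and let $\Gamma\subset A(\Qb)$ be a finitely generated subgroup of positive rank. Then either $\Gamma$ is dense in $A(\C)$, or its closure has dimension $g$ and there are an abelian variety $A'$ over $K$ and an isogeny $v:A\to A'\otimes_K\Qb$ with $v(\Gamma)\subset A'(\R)$.
\end{con}

Finite generation is not asked for in \cite{Mo}, but some such condition is necessary (Remark \ref{fg}).

Waldschmidt \cite{W94} proved Conjecture \ref{conMazur} when the rank is at least $g^2-g+1$. He obtained a result towards Conjecture \ref{conMomot} when the rank is at least $4g^2-2g+1$, and Momot reformulated it in terms of descent \cite[Sect.\,7.1]{Mo}. A quantitative version of the real case is in \cite{W99}. The bound $g^2-g+1$ is also the one quoted in \cite{Pr} and \cite{W17}, and we know of no improvement.

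We prove both conjectures for abelian varieties of CM type (Theorem \ref{CM}). The complex multiplication need not be defined over the ground field, and $\Gamma$ need not be stable under it. The result is a special case of a rank bound valid for all abelian varieties (Theorem \ref{density}).

\subsection{Counting the periods over $\Qb$. An example}

The idea is already visible in the CM case. Let $A$ be of CM type and defined over $K$. Suppose that a finitely generated Zariski-dense subgroup $\Gamma\subset A(K)\cap A(\R)^0$ is not dense in $A(\R)^0$. Then there is a linear form $\varphi\neq0$ which takes integer values on the real periods and on the real logarithms of the points of $\Gamma$. The hyperplane $\ker\varphi$ contains $g-1$ independent real periods. In general this leaves $g+1$ periods outside it, and that is the source of the bound $g^2-g+1$.

For $A$ of CM type, however, every period is a $\Qb$-linear combination of real ones. So $\varphi(\Lambda)$ lies in a number field $F$. Let $a_1,\dots,a_f$ be a basis of $F$ over $\Q$, and put
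$$G=A^f,\qquad \pi(x_1,\dots,x_f)=\sum_j a_jx_j,\qquad V=\ker(\varphi\circ\pi),\qquad \fw=\ker\pi .$$
Now $\nu(G)-\kappa=f$. The points of $\Gamma^f$ have logarithms in $V+\Q\Lambda^f$, so Theorem \ref{W} gives a proper subgroup $G'$ with
$$\lambda+2\dim G/G'\leq fc,\qquad c=\dim\fa/\pi(\fg'),$$
where $\lambda$ is the rank of $\Gamma^f$ modulo $G'$. The image of $F\Lambda$ spans $(\fa/\pi(\fg'))(\C)$ over $\C$, so it has dimension at least $fc$ over $\Q$. Hence $2\dim G/G'\geq fc$ and $\lambda=0$. This contradicts the Zariski-density of $\Gamma^f$.

\subsection{The origins}

The use of Theorem \ref{W} and of Weil restrictions for density questions is due to Waldschmidt \cite{W94}. The notions of descent and weak descent are Momot's \cite{Mo}.

Passing from rational to algebraic coefficients by means of a power of the group is the device behind Roy's strong six exponentials theorem for linear groups \cite{Roy}. A related idea occurs in Bertrand--Masser \cite{BM}. What we add is the observation that, for groups with an abelian part, this device also reduces the contribution of the \emph{periods}, and that in the CM case it removes the hypothesis on the rank. For powers of one CM elliptic curve our density statements follow from Masser's theorem on linear forms in elliptic logarithms \cite{Mas}.

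For tori, questions of density lead to Schanuel's conjecture \cite{Pr}, of which a proof has recently been announced (see \cite[Theorem 9.1]{ATG} for a report). That conjecture concerns the ordinary exponential function, and we do not use it.

\subsection{Outline of the paper}

Section 2 contains the statements. The criterion for descent is proved in Section 3. In Section 4 we derive from Theorem \ref{W} two estimates with algebraic coefficients, one for hyperplanes and one for lines. The first gives the density theorems in Section 5, and the second gives the theorem on one-parameter homomorphisms in Section 6. Section 7 collects applications and the counterexample.

\subsection{List of important symbols}

\begin{tabular}{lp{11cm}}
$\fa,\fb,\fg$ & the Lie algebras of $A,B,G$\\
$\bar G$, $x\mapsto\bar x$ & the complex conjugate of $G$ and the conjugation $G(\C)\to\bar G(\C)$\\
$\Lambda^+$ & $\Lambda\cap\fa(\R)$, for an abelian variety $A$ over $K$\\
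$\cN$ & the Weil restriction to $K$ of an abelian variety over $\Qb$\\
$H$ & the Zariski closure of $\{(\gamma,\bar\gamma):\gamma\in\Gamma\}$ in $G\times\bar G$\\
$G_\Gamma$ & the maximal real quotient (Theorem \ref{descent})\\
$\varepsilon(A)$ & $\dim_{\Qb}\Qb\Lambda-\dim A$\\
$\sigma_F(G)$ & $\rk\Lambda-\dim_FF\Lambda$
\end{tabular}

\section{Descent to real subfields}

\subsection{The main criterion for descent, in exact form}

Let $D$ be a subfield of $\C$ which is stable under complex conjugation and has degree two over $D_0=D\cap\R$. Let $G$ be a connected commutative algebraic group over $D$. Let $\Gamma\subset G(\C)$ be a subgroup which lies in no proper algebraic subgroup over $D$. We denote by $H$ the smallest algebraic subgroup of $G\times\bar G$ over $D$ which contains $(\gamma,\bar\gamma)$ for all $\gamma\in\Gamma$.

\begin{theorem}\label{descent}
There are an algebraic group $G_\Gamma$ over $D_0$ and a surjective homomorphism $v:G\to G_\Gamma\otimes D$ with the following properties.
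\begin{enumerate}
\item $v^{-1}(G_\Gamma(\R))=\{x\in G(\C):(x,\bar x)\in H(\C)\}$. In particular $v(\Gamma)\subset G_\Gamma(\R)$.
\item $\dim G_\Gamma=2\dim G-\dim H$.
\item If $G'$ is a commutative algebraic group over $D_0$ and $v':G\to G'\otimes D$ is a homomorphism with $v'(\Gamma)\subset G'(\R)$, then $v'$ is the composition of $v$ with a unique homomorphism defined over $D_0$.
\end{enumerate}
\end{theorem}

We call $G_\Gamma$ the \emph{maximal real quotient}. Let $\Gamma$ be the image of a real-analytic homomorphism $\Psi:\R\to G(\C)$. In Momot's terminology, $\Psi$ \emph{descends} if $\dim G_\Gamma=\dim G$, and \emph{descends weakly} if $\dim G_\Gamma>0$. The two halves of his main criterion \cite[Theorem 2.3.5]{Mo} are thus the two extreme cases of Statement 2. Theorem \ref{descent} is elementary. The arithmetic problem is to bound $\dim H$, or to compare $H$ with the closure of $\Gamma$.

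\subsection{Two theorems about density}

For an abelian variety $A$ over $\Qb$ we define the \emph{period excess}
$$\varepsilon(A)=\dim_{\Qb}\Qb\Lambda-\dim A .$$
It satisfies $0\leq\varepsilon(A)\leq\dim A$. It is invariant under isogenies and under complex conjugation, and it is additive on products. Hence it does not increase on passing to a quotient.

We say that $A$ is \emph{of CM type} if it is isogenous over $\Qb$ to a product of simple abelian varieties $A_j$ such that $\operatorname{End}(A_j)\otimes\Q$ is a CM field of degree $2\dim A_j$. Then $\varepsilon(A)=0$; see Lemma \ref{excess}. For $A$ over $K$, both notions refer to $A\otimes_K\Qb$.

\begin{theorem}\label{density}
Let $A$ be an abelian variety over $K$ and let $\Gamma\subset A(K)$ be a subgroup whose closure does not contain $A(\R)^0$. Then $A$ has a quotient $B\neq0$ over $K$ in which the image of $\Gamma$ has rank at most
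$$\varepsilon(B)\cdot(\dim B-1).$$
\end{theorem}

With the trivial estimate $\varepsilon(B)\leq\dim B$ one recovers Waldschmidt's bound. At the other end of the range there is no condition on the rank.

\begin{theorem}\label{CM}
\begin{enumerate}
\item Let $A$ be an abelian variety of CM type over $K$ and let $\Gamma\subset A(K)$ be finitely generated. Let $B$ be the identity component of the Zariski closure of $\Gamma$. Then the closure of $\Gamma$ contains $B(\R)^0$ as a subgroup of finite index.
\item Let $A$ be an abelian variety of CM type over $\Qb$ and let $\Gamma\subset A(\Qb)$ be finitely generated and Zariski-dense. Let $v:A\to A_\Gamma\otimes_K\Qb$ be the maximal real quotient. Then the closure of $\Gamma$ in $A(\C)$ has finite index in $v^{-1}(A_\Gamma(\R))$, and its dimension is $2\dim A-\dim A_\Gamma$.
\end{enumerate}
In particular, Conjectures \ref{conMazur} and \ref{conMomot} hold for abelian varieties of CM type.
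\end{theorem}

\subsection{A real-analytic theorem about transcendence}

\textbf{Setting.} The group $G$ is defined over $\Qb$, and $\Psi:\R\to G(\C)$ is a non-zero real-analytic homomorphism with Zariski-dense image. The group $H$ is attached to $\Gamma=\Psi(\R)$; it is connected. We extend $\Psi$ holomorphically to $\C$ and denote by $Y$ the $\Q$-span of the numbers $z\in\R\cup i\R$ at which this extension takes an algebraic value. We put
$$r=\rk\big(\R\cap\Psi^{-1}(G(\Qb))\big),\qquad k=\rk(\R\cap\ker\Psi).$$
For a subfield $F\subset\Qb$, the number $\sigma_F(H)=\rk\Lambda_H-\dim_FF\Lambda_H$ counts the $F$-linear relations among the periods of $H$.

\begin{theorem}\label{line}
Suppose that $\dim H\geq2$. For every subfield $F\subset\Qb$ we have
$$(\dim H-1)\cdot\dim_FFY\;\leq\;\nu(H)-\sigma_F(H)-k .$$
Moreover $\dim_{\Qb}\Qb Y\geq r$.
\end{theorem}

The case $F=\Q$ is the classical inequality from which Theorems 2.5.1 and 2.5.2 of \cite{Mo} are deduced. The term $\sigma_F(H)$ is the gain. It allows us to treat abelian varieties of CM type like tori.

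\begin{corollary}\label{lineCM}
Let $G$ be isogenous to the product of a torus and an abelian variety of CM type. If $r\geq2$, then $\dim H\leq2$. If $r+k\geq3$, then $\dim H=1$. In particular, if $r\geq2$ and $\dim G\geq2$, then $\dim G=2$ and $\Psi$ descends to $K$.
\end{corollary}

For comparison, when $G$ is an abelian variety, \cite[Theorem 2.5.1]{Mo} needs $\dim_\Q Y\geq3$, and $\dim_\Q Y=3$ suffices there only if $\dim G\geq3-k$.

\subsection{What is not proved}

If $A$ is simple and $\varepsilon(A)=\dim A$, then Theorem \ref{density} gives Waldschmidt's bound and nothing better. The first case left open is that of a simple abelian surface without complex multiplication and a group of rank one or two. Rank two is the equality case of Theorem \ref{W}, just as the four exponentials problem is for $\Gm^2$.

\section{Proof of the criterion for descent}

\begin{proof}[Proof of Theorem \ref{descent}]
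The involution $(x,y)\mapsto(\bar y,\bar x)$ fixes the points $(\gamma,\bar\gamma)$ and permutes the algebraic subgroups of $G\times\bar G$ over $D$. So it preserves $H$. By hypothesis $H$ projects onto $G$, and hence also onto $\bar G$. Put $N=\{x\in G:(x,0)\in H\}$. Then $\{y\in\bar G:(0,y)\in H\}=\bar N$.

By Goursat's lemma, $H$ is the inverse image of the graph of an isomorphism
$$\theta:G/N\longrightarrow\bar G/\bar N$$
over $D$. The stability of $H$ under the involution says that $\theta(x)=y$ implies $\theta(\bar y)=\bar x$. In other words $\bar\theta\circ\theta=\mathrm{id}$, so $\theta$ is a descent datum for $D/D_0$. Since $G/N$ is quasi-projective, the datum is effective \cite{We}. It defines a group $G_\Gamma$ over $D_0$ with $G_\Gamma\otimes D=G/N$, whose real points are the solutions of $\theta(x)=\bar x$. Let $v$ be the quotient map. Statement 1 is then clear, and Statement 2 follows from $\dim H=\dim G+\dim N$.

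Let $v'$ be as in Statement 3. The algebraic subgroup $\{(x,y):v'(x)=\overline{v'}(y)\}$ contains all points $(\gamma,\bar\gamma)$, and therefore contains $H$. So $v'$ vanishes on $N$, and the induced homomorphism $w$ on $G/N$ satisfies $w=\bar w\circ\theta$. This means that $w$ is defined over $D_0$. It is unique because $v$ is surjective.
\end{proof}

\section{From rational to algebraic coefficients}

\subsection{Table of symbols used during the proofs}

\begin{tabular}{lp{11cm}}
$F$ & a number field contained in $\Qb$\\
$a_1,\dots,a_f$ & a basis of $F$ over $\Q$\\
$\pi$ & the map $\fg(\C)^f\to\fg(\C)$, $(x_j)\mapsto\sum_ja_jx_j$
\end{tabular}

\medskip\noindent
The map $\pi$ is surjective and defined over $\Qb$. For every $\Q$-subspace $M\subset\fg(\C)$ we have $\pi(M^f)=FM$.

\subsection{Hyperplanes}

We say that a linear form \emph{kills} an abelian subvariety if it vanishes on its Lie algebra. Among the abelian subvarieties killed by a given form there is a largest one. The following lemma is a variant of Waldschmidt's theorem on hyperplanes \cite[Theorem 1.1]{W88}.

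\begin{lemma}\label{hyp}
Let $B$ be an abelian variety over $\Qb$, let $\psi$ be a linear form on $\fb(\C)$, and put $d=\dim_{\Qb}\psi(\fb)$. Let $B_0$ be the largest abelian subvariety killed by $\psi$. Then every finite-dimensional $\Q$-space $M$ with $\Lambda_B\subset M\subset\cL_B$ satisfies
$$\dim_\Q M/(M\cap\fb_0(\C))\leq d\cdot\dim_\Q\psi(M).$$
\end{lemma}

\begin{proof}
We use induction on $\dim B$. If $\psi=0$, then $B_0=B$ and there is nothing to prove. Otherwise we apply Theorem \ref{W} with $V=\ker\psi$, $\fw=\fb\cap V$ and $Y=M\cap V$. Here $\fw$ has codimension $d$ in $\fb$, and $\nu(B)-\kappa=\dim_\Q\psi(\Q\Lambda_B)$. We obtain an abelian subvariety $B'$ such that $c=\dim\fb/(\fw+\fb')\geq1$ and
$$\lambda+2\dim B/B'\leq c\cdot\dim_\Q\psi(\Q\Lambda_B).$$
The left side is the dimension of the image of $Y+\Q\Lambda_B$ in $(\fb/\fb')(\C)$. The space $Y+\Q\Lambda_B$ has codimension $\dim_\Q\psi(M)-\dim_\Q\psi(\Q\Lambda_B)$ in $M$. Put $M'=M\cap\fb'(\C)$. Since $c\geq1$, we get
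\begin{equation}\label{step}
\dim_\Q M/M'\leq c\cdot\dim_\Q\psi(M).
\end{equation}
Now $B'\neq B$, $\Lambda_{B'}\subset M'\subset\cL_{B'}$ and $\dim_{\Qb}\psi(\fb')=d-c$. The largest abelian subvariety of $B'$ killed by $\psi$ lies in $B_0$. So the induction hypothesis gives
$$\dim_\Q M'/(M'\cap\fb_0(\C))\leq(d-c)\cdot\dim_\Q\psi(M).$$
Adding \eqref{step} completes the proof.
\end{proof}

\begin{prop}\label{hypF}
Let $A$ be an abelian variety over $\Qb$ and let $\varphi\neq0$ be a linear form on $\fa(\C)$. Put $\fs=\fa\cap\ker\varphi$ and $d=\dim\fa/\fs$. Let $\Omega$ be the $\Qb$-span of the image of $\Lambda$ in $(\fa/\fs)(\C)$.

Let $u_1,\dots,u_\ell\in\cL_A$ satisfy $\varphi(u_j)\in F\varphi(\Lambda)$, and let $\Gamma$ be the group generated by the points $\exp u_j$. Let $B_0$ be the largest abelian subvariety of $A^f$ killed by $\varphi\circ\pi$, and let $\lambda_0$ be the rank of the image of $\Gamma^f$ in $A^f/B_0$. Then
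$$\lambda_0/f+\dim_{\Qb}\Omega\;\leq\; d\cdot\dim_FF\varphi(\Lambda).$$
\end{prop}

\begin{proof}
We apply Lemma \ref{hyp} with $B=A^f$, $\psi=\varphi\circ\pi$ and $M=(\Q\Lambda+\Q u_1+\dots+\Q u_\ell)^f$. The space $\psi(\fa^f)=\varphi(\fa)$ has dimension $d$ over $\Qb$, and $\psi(M)=F\varphi(\Lambda)$. Hence
$$\lambda_0+\dim_\Q\big(\text{image of $\Q\Lambda^f$ in $(\fa^f/\fb_0)(\C)$}\big)\leq df\cdot\dim_FF\varphi(\Lambda).$$
The space $\pi(\fb_0)$ lies in $\fa$ and in $\ker\varphi$, so it lies in $\fs$. Therefore $\pi$ maps the image of $\Q\Lambda^f$ onto the $F$-span of the image of $\Lambda$ in $(\fa/\fs)(\C)$. This span has dimension at least $\dim_{\Qb}\Omega$ over $F$, hence at least $f\dim_{\Qb}\Omega$ over $\Q$.
\end{proof}

\subsection{Lines}

We call a complex line in the complexification of a $\Qb$-vector space $E$ \emph{generic} if it lies in the complexification of no proper $\Qb$-subspace of $E$.

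\begin{lemma}\label{lin}
Let $G$ be a connected commutative algebraic group over $\Qb$. Let $\rho:\fg\to E$ be a surjective $\Qb$-linear map onto a space of dimension $e\geq1$, and let $L\subset E(\C)$ be a generic line. Put $\kappa=\rk(\Lambda\cap\rho^{-1}L)$. Then every finite-dimensional $\Q$-space $Y\subset\cL_G\cap\rho^{-1}L$ satisfies
$$(e-1)\cdot\dim_\Q\rho(Y)\leq\nu(G)-\kappa .$$
\end{lemma}

\begin{proof}
Put $s=\dim_\Q\rho(Y)$. For $e=1$ the assertion follows from $\nu(G)\geq\rk\Lambda$. Let $e\geq2$; we use induction on $\dim G$. Theorem \ref{W}, with $V=\rho^{-1}L$ and $\fw=\ker\rho$, gives a subgroup $G'$ such that $c=\dim E/\rho(\fg')\geq1$ and
\begin{equation}\label{Wline}
\big(\lambda+\nu(G/G')\big)(e-1)\leq c\,\big(\nu(G)-\kappa\big).
\end{equation}
If $G'=0$, then $c=e$ and $\lambda\geq s-\kappa$, and \eqref{Wline} gives the assertion.

If $G'\neq0$, consider the map $\rho''$ from the Lie algebra of $G''=G/G'$ onto $E''=E/\rho(\fg')$. As $L$ is generic, it maps isomorphically onto a generic line $L''\subset E''(\C)$. So the image $Y''$ of $Y$ satisfies $\dim_\Q\rho''(Y'')=s$. Let $\kappa''$ be the rank of $\Lambda_{G''}\cap\rho''^{-1}L''$. Then $\lambda\geq s-\kappa''$, and by induction $\nu(G'')-\kappa''\geq s(c-1)$. Hence $\lambda+\nu(G'')\geq sc$, and the assertion again follows from \eqref{Wline}.
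\end{proof}

\begin{prop}\label{linF}
Let $\Phi(z)=\exp_G(zw)$ be a one-parameter homomorphism with Zariski-dense image in a group $G$ over $\Qb$ of dimension at least $2$. Put $k=0$ if $\Phi$ is injective and $k=1$ otherwise. Let $Y\subset\C$ be a finite-dimensional $\Q$-space with $Yw\subset\cL_G$. Then for every subfield $F\subset\Qb$,
$$(\dim G-1)\cdot\dim_FFY\leq\nu(G)-\sigma_F(G)-k .$$
\end{prop}

\begin{proof}
The right side is at least $\dim_FF\Lambda-k\geq0$, so we may assume $Y\neq0$. Then the line $L=\C w$ contains a non-zero element of $\cL_G$. Theorem \ref{AST} and the Zariski-density show that $L$ is generic in $\fg(\C)$.

The $F$-linear relations among finitely many vectors are generated by finitely many relations. So we may assume that $F$ is a number field. We apply Lemma \ref{lin} to the group $G^f$, the map $\pi$ and the space $(Yw)^f$. We have $\nu(G^f)=f\nu(G)$ and $\dim_\Q\pi((Yw)^f)=f\dim_FFY$. The kernel of $\pi$ on $\Q\Lambda^f$ has dimension $f\sigma_F(G)$, and $F\Lambda\cap L$ has dimension at least $fk$ over $\Q$. Hence $\kappa\geq f(\sigma_F(G)+k)$. It remains to divide by $f$.
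\end{proof}

\section{Proof of the two theorems about density}

\subsection{The period excess}

\begin{lemma}\label{excess}
Let $A$ be an abelian variety of dimension $g$ over $\Qb$ on which a CM field of degree $2e$ acts up to isogeny. Let $s$ be the number of pairs of conjugate embeddings of this field such that both members occur in its action on $\fa$. Then $\varepsilon(A)\leq sg/e$. Every abelian variety of CM type has period excess zero.
\end{lemma}

\begin{proof}
The $\Qb$-linear map $\Lambda\otimes\Qb\to\fa(\C)$ has image $\Qb\Lambda$ and commutes with the action of the field. Its source is the sum of $2e$ eigenspaces of dimension $g/e$. The eigenspace of an embedding which does not occur in $\fa$ maps to zero, and at most $e+s$ embeddings occur. So $\dim_{\Qb}\Qb\Lambda\leq(e+s)g/e$.

If $e=g$, then each embedding occurs exactly once in $\Lambda\otimes\C$, which is the sum of $\fa(\C)$ and its conjugate. Hence $s=0$. The last assertion follows by additivity.
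\end{proof}

\subsection{Proof of Theorem \ref{density}}

For an abelian variety $A$ over $K$, the group $\Lambda^+$ is a lattice in $\fa(\R)$, and $A(\R)^0=\fa(\R)/\Lambda^+$ has finite index in $A(\R)$. A basis of $\Lambda^+$ is a basis of $\fa(\C)$ over $\C$.

Under the hypothesis of the theorem, some non-trivial character of $A(\R)^0$ vanishes on $\Gamma\cap A(\R)^0$. So there is a real linear form $\varphi\neq0$ on $\fa(\R)$ which takes integer values on $\fa(\R)\cap\exp^{-1}(\Gamma)$. We extend it $\C$-linearly. Let $B$ be the quotient of $A$ by the largest abelian subvariety over $K$ which is killed by $\varphi$. Then $B\neq0$, and $\varphi$ factors through $\fb(\C)$. The image of $\Lambda_A^+$ has finite index in $\Lambda_B^+$.

Replacing $A$ by $B$, and points of $\Gamma$ by multiples, we are reduced to the following situation:
\begin{enumerate}
\item[(a)] $\varphi\neq0$ and $\varphi(\Lambda^+)\subset\Q$;
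\item[(b)] $\varphi$ kills no non-zero abelian subvariety of $A$ over $K$;
\item[(c)] $\Gamma\subset A(K)$ is freely generated by $\exp u_1,\dots,\exp u_\ell$, where $u_j\in\fa(\R)$ and $\varphi(u_j)\in\Q$.
\end{enumerate}
We have to show that $\ell\leq\varepsilon(A)(\dim A-1)$.

Put $b=\dim_{\Qb}\Qb\varphi(\Lambda)$. We choose a Galois number field $F$ containing $i$ such that $\dim_FF\varphi(\Lambda)=b$. Let $a_1,\dots,a_n$ be a basis of $F\cap\R$ over $\Q$. We use the basis $a_1,\dots,a_n,ia_1,\dots,ia_n$ of $F$, so that $f=2n$. By (a) we have $\Q\subset F\varphi(\Lambda)$. So Proposition \ref{hypF} applies, and we keep its notation.

\begin{lemma}\label{points}
We have $\lambda_0=f\ell$.
\end{lemma}

\begin{proof}
We have to show that $\Gamma^f\cap B_0=0$. Write $A^f=A^n\times A^n$. Then
$$\varphi\circ\pi(x,y)=\psi_0(x)+i\psi_0(y),\qquad \psi_0(x_1,\dots,x_n)=\sum_ja_j\varphi(x_j),$$
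and $\psi_0(\bar x)=\overline{\psi_0(x)}$. The map $(x,y)\mapsto(-y,x)$ multiplies $\varphi\circ\pi$ by $i$, and the map $(x,y)\mapsto(\bar x,-\bar y)$ conjugates it. By maximality, $B_0$ is stable under both.

Let $(P,Q)\in\Gamma^f\cap B_0$. As $P$ and $Q$ are real, $B_0$ contains $(P,-Q)$. Hence it contains $(2P,0)$ and $(2Q,0)$. So it suffices to prove that a point $R\in\Gamma^n$ with $(R,0)\in B_0$ is a torsion point.

Let $C\subset A^n$ be the identity component of the Zariski closure of $\Z R$. It is an abelian subvariety over $K$, and it is killed by $\psi_0$. Let $(\omega_1,\dots,\omega_n)\in\Lambda_C^+$. Then $\omega_j\in\Lambda^+$, so $\varphi(\omega_j)\in\Q$, and $\sum_ja_j\varphi(\omega_j)=0$. The $a_j$ are linearly independent over $\Q$, whence $\varphi(\omega_j)=0$ for all $j$. Since $\Lambda_C^+$ spans the Lie algebra of $C$ over $\C$, the form $\varphi$ kills each projection of $C$ to $A$. By (b) these projections are zero. So $C=0$.
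\end{proof}

\begin{lemma}\label{periods}
We have $\dim_{\Qb}\Omega\geq d+b-1$ and $b\leq1+\varepsilon(A)$.
\end{lemma}

\begin{proof}
Let $\Omega^+\subset\Omega$ be the $\Qb$-span of the image of $\Lambda^+$. It spans $(\fa/\fs)(\C)$ over $\C$, so $\dim_{\Qb}\Omega^+\geq d$. By (a), $\varphi(\Omega^+)=\Qb$, while $\varphi(\Omega)$ has dimension $b$. So $\Omega/\Omega^+$ has dimension at least $b-1$. This gives the first inequality. The space $\Omega/\Omega^+$ is also a quotient of $\Qb\Lambda/\Qb\Lambda^+$, which has dimension $\varepsilon(A)$. This gives the second.
\end{proof}

Proposition \ref{hypF} and the two lemmas yield $\ell+d+b-1\leq db$. Therefore
$$\ell\leq(b-1)(d-1)\leq\varepsilon(A)(\dim A-1),$$
and Theorem \ref{density} is proved.\qed

\subsection{Proof of Theorem \ref{CM}}

For Statement 1, note that $B$ is defined over $K$ and that $\varepsilon(B)=0$ by Lemma \ref{excess}. The group $\Gamma_0=\Gamma\cap B(K)$ has finite index in $\Gamma$ and is Zariski-dense in $B$. Its image in any non-zero quotient of $B$ is infinite and finitely generated, so it has positive rank. By Theorem \ref{density} the closure of $\Gamma_0$ contains $B(\R)^0$. The closure of $\Gamma$ lies in finitely many cosets of $B(\R)$, so the index is finite.

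For Statement 2, let $\cN$ be the Weil restriction of $A$ to $K$. Then $\cN\otimes_K\Qb=A\times\bar A$ is of CM type. The map $x\mapsto(x,\bar x)$ identifies $A(\C)$ with $\cN(\R)$ and $A(\Qb)$ with $\cN(K)$. The Zariski closure $H'$ of $\Gamma$ in $\cN$ is a model of $H$ over $K$. By Statement 1 the closure of $\Gamma$ has finite index in $H'(\R)$. By Theorem \ref{descent}, $H'(\R)=v^{-1}(A_\Gamma(\R))$, and this Lie group has dimension $\dim H=2\dim A-\dim A_\Gamma$.

In Conjecture \ref{conMazur}, the group $A(\Q)$ is finitely generated. It is Zariski-dense, because its Zariski closure is an infinite subgroup defined over $\Q$. So Statement 1 applies with $B=A$. In Conjecture \ref{conMomot}, the group $\Gamma$ is Zariski-dense, and simplicity implies that either $A_\Gamma=0$ or $v$ is an isogeny. So Statement 2 applies.\qed

\begin{remark}\label{fg}
Let $A$ be an abelian variety of CM type over $K$ which is simple over $\Qb$, of dimension $g\geq2$. Let $\omega\neq0$ be a purely imaginary period. Let $\Gamma$ be generated by $\exp(\Q\omega)$ and a point of infinite order in $A(K)$. By Theorem \ref{CM} the closure of $\Gamma$ has dimension $g+1$, which is neither $g$ nor $2g$. So finite generation cannot simply be dropped from Conjecture \ref{conMomot}.
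\end{remark}

\section{Proof of the theorem about transcendence}

\subsection{An auxiliary lemma}

\begin{lemma}\label{realpar}
Let $G$ and $w$ be as in Proposition \ref{linF}. Let $t_1,\dots,t_r$ be real numbers which are linearly independent over $\Q$ and satisfy $t_jw\in\cL_G$. Then they are linearly independent over $\Qb$.
\end{lemma}

\begin{proof}
Suppose not. Taking real or imaginary parts, we find a non-trivial relation $\sum_j\beta_jt_j=0$ with $\beta_j\in K$. By Theorem \ref{AST} there is a connected algebraic subgroup $G_1\subset G^r$ such that $(t_1w,\dots,t_rw)\in\fg_1(\C)$ and $\sum_j\beta_jx_j=0$ on $\fg_1(\C)$.

The rational solutions of $\sum_j\beta_jn_j=0$ form a proper subspace of $\Q^r$. Let $m\in\Z^r$ be a non-zero vector orthogonal to it. A basis of the discrete group $\Lambda_G$ is linearly independent over $\R$, and the $\beta_j$ are real. Hence every period $(\omega_j)$ of $G_1$ satisfies $\sum_jm_j\omega_j=0$.

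Consider the homomorphism $G_1\to G$ given by $(x_j)\mapsto\sum_jm_jx_j$. The complex Lie algebra of its image contains $(\sum_jm_jt_j)w$, which is a non-zero multiple of $w$. So the homomorphism is surjective, and it maps $\Lambda_{G_1}$ onto a subgroup of finite index in $\Lambda_G$. It follows that $\Lambda_G=0$, so $G$ is a vector group. Then $t_1w$ is an algebraic vector, and the image of $\Phi$ is an algebraic subgroup of dimension one. This contradicts $\dim G\geq2$.
\end{proof}

\subsection{Proof of Theorem \ref{line} and of Corollary \ref{lineCM}}

The map $\Phi(z)=\big(\Psi(z),\overline{\Psi(\bar z)}\big)$ is a holomorphic homomorphism from $\C$ to $H(\C)$ with Zariski-dense image. It is not injective if $k=1$. For $z\in\R\cup i\R$ we have $\bar z=\pm z$, so $\Phi(z)$ is algebraic whenever $\Psi(z)$ is. The inequality of Theorem \ref{line} now follows from Proposition \ref{linF}, applied to $H$ and to the finite-dimensional subspaces of $Y$. The estimate $\dim_{\Qb}\Qb Y\geq r$ is Lemma \ref{realpar}.

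In the situation of the corollary, $H$ is a connected subgroup of $G\times\bar G$. So it is again isogenous to the product of a torus and an abelian variety of CM type. Hence $\nu(H)=\rk\Lambda_H$, and Lemma \ref{excess} gives
$$\nu(H)-\sigma_{\Qb}(H)=\dim_{\Qb}\Qb\Lambda_H=\dim H .$$
If $n=\dim H\geq2$, the theorem says that $r(n-1)\leq n-k$. This implies $r+k\leq2$, and $n=2$ if $r=2$. The last assertion follows from $\dim G\leq\dim H$ and Theorem \ref{descent}.\qed

\section{Applications and further theorems}

\subsection{Density of rational points}

\begin{corollary}\label{simple}
\begin{enumerate}
\item Let $A$ be a simple abelian variety of dimension $g$ over a real number field. The closure of every group of rational points of rank $>\varepsilon(A)(g-1)$ contains $A(\R)^0$.
\item Let $A$ be a simple abelian variety of dimension $g$ over $\Qb$ which is not isogenous to one with a model over $K$. Every subgroup of $A(\Qb)$ of rank $>2\varepsilon(A)(2g-1)$ is dense in $A(\C)$.
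\end{enumerate}
\end{corollary}

\begin{proof}
In Statement 1, a rational point of infinite order generates a Zariski-dense subgroup. So the rank is unchanged in every non-zero quotient over $K$, and Theorem \ref{density} applies.

In Statement 2, a proper non-zero abelian subvariety of $\cN$ over $K$ would become isogenous to $A$ or $\bar A$ over $\Qb$, and hence to both. So $\cN$ is simple. It has dimension $2g$ and period excess $2\varepsilon(A)$, and we apply Theorem \ref{density} to it.
\end{proof}

\begin{example}
The Jacobian of a smooth curve $y^5=x(x-1)(x-t)$ has dimension four. The field $\Q(e^{2\pi i/5})$ acts on the differentials $dx/y^2$, $dx/y^3$, $dx/y^4$, $x\,dx/y^4$, so Lemma \ref{excess} applies with $e=2$ and $s=1$. If the Jacobian is simple over the real number field $\Q(t)$, then rank $7$ suffices for density, where Waldschmidt's theorem requires rank $13$.
\end{example}

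\begin{example}
Let $J$ be the Jacobian of $y^2=x^5+2$ and let $P$ be the class of $(-1,1)-\infty$. We claim that $\Z P$ is dense in $J(\R)$.

The surface $J$ is simple and has complex multiplication by $\Q(e^{2\pi i/5})$. The group $J(\R)$ is connected, since $x^5+2$ has only one real root. By Theorem \ref{CM} it suffices to show that $P$ has infinite order.

The curve has good reduction at $3$, with $4$ points over $\mathbb{F}_3$ and $10$ points over $\mathbb{F}_9$. So $J(\mathbb{F}_3)$ has order $10$. There is no rational point of order two, as $x^5+2$ is irreducible. Hence, if $P$ were a torsion point, it would have order $5$. Then there would be a polynomial $q\in\Q[x]$ with $x^5+2-q^2=(x+1)^5$. The coefficient of $x^4$ shows that this is impossible.
\end{example}

\begin{corollary}
Let $A$ be an abelian variety of CM type over a number field $D$. Let $\Gamma\subset A(D)$ be a subgroup which is Zariski-dense in the Weil restriction of $A$ to $\Q$. Then the closure of $\Gamma$ is open in the product of the groups $A(D_v)$ over all archimedean places $v$.
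\end{corollary}

\begin{proof}
The Weil restriction is of CM type, and the product is its group of real points. Apply Theorem \ref{CM}.
\end{proof}

\subsection{Linear independence of real coordinates of algebraic logarithms}

Theorem \ref{CM} determines the linear relations with rational coefficients among the real coordinates of a logarithm. Algebraic coefficients give no further relations.

\begin{theorem}
Let $A$ be an abelian variety of CM type over $\Qb$ and let $\omega_1,\dots,\omega_{2g}$ be a basis of $\Lambda$. Let $u=\sum_jt_j\omega_j\in\cL_A$ with $t_j\in\R$. Then every subfamily of $1,t_1,\dots,t_{2g}$ which is linearly independent over $\Q$ is linearly independent over $\Qb$. In particular, each $t_j$ is rational or transcendental.
\end{theorem}

\begin{proof}
We view $u$ as a real logarithm of a point of $\cN(K)$, so that $\Lambda$ becomes $\Lambda_\cN^+$. Let $B$ be the identity component of the Zariski closure of the multiples of this point. We replace $u$ by a non-zero multiple and subtract a real period, which does not change the $\Q$-span of $1,t_1,\dots,t_{2g}$. In this way we achieve that $u\in\fb(\R)$ and that $\Gamma=\Z\exp u$ is Zariski-dense in $B$. The $t_j$ are now rational combinations of the coordinates of $u$ in a basis of $\Lambda_B^+$. So it suffices to show that these coordinates and $1$ are linearly independent over $\Qb$.

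A non-trivial relation gives a linear form $\varphi\neq0$ on $\fb(\C)$ which takes algebraic values on $\Lambda_B^+$ and at $u$. Since $\varepsilon(B)=0$, we have $\Qb\Lambda_B=\Qb\Lambda_B^+$. So there is a number field $F$ containing $\varphi(\Lambda_B)$ and $\varphi(u)$, and then $F\varphi(\Lambda_B)=F$.

Proposition \ref{hypF}, applied to $B$, gives $\lambda_0/f+\dim_{\Qb}\Omega\leq d$. As $\Omega$ spans a complex space of dimension $d$, this forces $\lambda_0=0$. But $\Gamma^f$ is Zariski-dense in $B^f$, and $B_0\neq B^f$ because $\varphi\neq0$. This is a contradiction.
\end{proof}

\subsection{Variations on the six exponentials theorem}

The next corollary strengthens \cite[Corollary 7.2.1]{Mo} for curves with complex multiplication. That result needs three collinear numbers $a_j$ and a condition on $b$. The value of $\wp$ at a pole is counted as algebraic.

\begin{corollary}
Let $\wp$ be a Weierstra\ss{} function with algebraic invariants, with complex multiplication and with lattice $\Lambda$. Let $b$ be a non-zero complex number.
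\begin{enumerate}
\item If $a_1,a_2,a_3\in\C$ are linearly independent over $\Q$, then one of the six numbers $\wp(a_j)$, $e^{ba_j}$ is transcendental.
\item Let $a_1,a_2\in\C^{*}$ have a real irrational ratio. Suppose that $ba_1\notin\R\cup i\R$ or that $\R a_1\cap\Lambda=0$. Then one of the four numbers $\wp(a_j)$, $e^{ba_j}$ is transcendental.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $E$ be the elliptic curve of $\wp$ and put $G=\Gm\times E$. The homomorphism $\Phi(z)=(e^{bz},\exp_Ez)$ has Zariski-dense image, and $\nu(G)-\sigma_{\Qb}(G)=2$. Suppose that all the numbers in question are algebraic.

In Statement 1, the $a_j$ are linearly independent over $\Qb$, by Theorem \ref{AST} for $\Gm^3$, that is, by Baker's theorem. Proposition \ref{linF} then gives $3\leq2$.

In Statement 2, Corollary \ref{lineCM} applied to $\Psi(t)=\Phi(a_1t)$ gives $\dim H=2$. So the projections of $H$ to $\Gm\times\Gm$ and to $E\times\bar E$ both have dimension one. The first fact means that $ba_1$ and its conjugate are linearly dependent over $\Q$, whence $ba_1\in\R\cup i\R$. The second shows that $\exp_E(\R a_1)$ lies in a compact Lie group of dimension one, whence $\R a_1\cap\Lambda\neq0$. This contradicts the hypothesis.
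\end{proof}

\subsection{On Momot's conjecture for commutative groups}

Conjecture 1.2.6 of \cite{Mo} concerns a commutative group $G$ over $\Qb$ and a proper connected real-analytic submanifold $C\subset G(\C)$. It assumes that $C$ contains a dense subgroup $\Gamma\subset G(\Qb)$ in which every non-trivial element generates a Zariski-dense subgroup of $G$. It predicts a surjective homomorphism $v:G\to G'\otimes_K\Qb$, with $\dim G'>0$, such that $v(C)=G'(\R)$. The following counterexample adapts Langevin's skew-symmetric matrix of logarithms (see \cite{W96}).

\begin{prop}
The conjecture is false for $G=\Gm^3$.
\end{prop}

\begin{proof}
For $0\leq j\leq3$ and $1\leq l\leq3$ choose twelve multiplicatively independent algebraic numbers $\eta_{jl}$ of modulus one. For example, take quotients $\varpi/\bar\varpi$ of Gaussian primes lying over distinct split primes. Let $\Gamma$ be generated by
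$$\gamma_0=(\eta_{01},\eta_{02},\eta_{03}),\qquad \gamma_1=(\eta_{11},\,2\eta_{12},\,3\eta_{13}),$$
$$\gamma_2=(\tfrac12\eta_{21},\,\eta_{22},\,5\eta_{23}),\qquad \gamma_3=(\tfrac13\eta_{31},\,\tfrac15\eta_{32},\,\eta_{33}).$$
If a character $m\in\Z^3$ is trivial at $\prod_j\gamma_j^{n_j}$, then $\prod_{j,l}\eta_{jl}^{n_jm_l}=1$. So $m=0$ or $n=0$. Thus every non-trivial element of $\Gamma$ generates a Zariski-dense subgroup.

The vectors $\log|\gamma_1|,\log|\gamma_2|,\log|\gamma_3|$ are the rows of a skew-symmetric matrix. They span the plane $\Pi\subset\R^3$ orthogonal to $(\log5,-\log3,\log2)$, and this same vector gives the linear relation among them. Its entries are linearly independent over $\Q$. By Kronecker's theorem the three rows generate a dense subgroup of $\Pi$, and the powers of $\gamma_0$ are dense in $(S^1)^3$. Hence the closure of $\Gamma$ is
$$C=\{x\in(\C^{*})^3:\log|x|\in\Pi\},$$
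which is connected and of dimension five.

Suppose that a character $x^m\bar x^{m'}$ is trivial on $C$. Restricting to $(S^1)^3$ gives $m=m'$. Then $m$ is orthogonal to $\Pi$, so $m=0$. Therefore $H=G\times\bar G$, and Theorem \ref{descent} shows that the maximal real quotient is trivial. So no homomorphism $v$ as predicted exists.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ATG} \emph{Arithmetic Tensor Geometry and the Cost of Sharing Information}, preprint, arXiv:2612.21913 (2026).

\bibitem{BM} D.~Bertrand and D.~Masser, \emph{Linear forms in elliptic integrals}, Invent. Math. 58 (1980), 283--288.

\bibitem{HW} A.~Huber and G.~W\"ustholz, \emph{Transcendence and Linear Relations of 1-Periods}, Cambridge Tracts in Math. 227, Cambridge Univ. Press, 2022.

\bibitem{Mas} D.~Masser, \emph{Elliptic Functions and Transcendence}, Lecture Notes in Math. 437, Springer, 1975.

\bibitem{Ma92} B.~Mazur, \emph{The topology of rational points}, Experiment. Math. 1 (1992), 35--45.

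\bibitem{Ma95} B.~Mazur, \emph{Speculations about the topology of rational points: an update}, Ast\'erisque 228 (1995), 165--182.

\bibitem{Mo} A.~L.~Momot, \emph{Density of rational points on commutative group varieties and small transcendence degree (long version)}, arXiv:1011.3368 (2010).

\bibitem{Pr} D.~Prasad, \emph{An analogue of a conjecture of Mazur: a question in Diophantine approximation on tori}, arXiv:math/0204359 (2002).

\bibitem{Roy} D.~Roy, \emph{Matrices whose coefficients are linear forms in logarithms}, J. Number Theory 41 (1992), 22--47.

\bibitem{W88} M.~Waldschmidt, \emph{On the transcendence method of Gel'fond and Schneider in several variables}, in: New Advances in Transcendence Theory (A.~Baker, ed.), Cambridge Univ. Press, 1988, 375--398.

\bibitem{W94} M.~Waldschmidt, \emph{Densit\'e des points rationnels sur un groupe alg\'ebrique}, Experiment. Math. 3 (1994), 329--352; erratum, ibid. 4 (1995), 255.

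\bibitem{W96} M.~Waldschmidt, \emph{Dependence of logarithms on commutative algebraic groups}, Rocky Mountain J. Math. 26 (1996), 1199--1223.

\bibitem{W99} M.~Waldschmidt, \emph{Density measure of rational points on Abelian varieties}, Nagoya Math. J. 155 (1999), 27--53.

\bibitem{W17} M.~Waldschmidt, \emph{On a question of B.~Mazur and the density of rational points on Abelian varieties}, lecture abstract, National University of Singapore, February 2017.

\bibitem{We} A.~Weil, \emph{The field of definition of a variety}, Amer. J. Math. 78 (1956), 509--524.

\bibitem{Wu} G.~W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. 129 (1989), 501--517.

\end{thebibliography}

\end{document}
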